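# Manin's conjecture for split cubic surfaces over $\mathbb F_q(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant, for rational curves on every smooth split cubic surface over a sufficiently large finite field of odd characteristic. Only the 27 lines are removed, and the whole nef cone is counted. The main step shows that the singular space of quasi-maps to the spectrum of the Cox ring behaves cohomologically like a vector space, in a range linear in the degree.

## 1. Introduction

Banerjee [Ba] studies the stable cohomology of spaces of maps from a curve to $\mathbb P^r$, with its weights, using a sign-twisted resolution of the discriminant. The arithmetic aim of such computations, going back to Batyrev and Ellenberg–Venkatesh, is Manin's conjecture over function fields.

Let $X$ be a split del Pezzo surface over $\mathbb F_q$, of Picard rank $\rho$ and with canonical class $K$. A *line* is a $(-1)$-curve. For a class $\beta$ put
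$$|\beta|=-K\cdot\beta,\qquad \ell(\beta)=\min_{E\text{ a line}}\beta\cdot E .$$
Let $M_\beta$ be the space of morphisms $\mathbb P^1\to X$ of class $\beta$ whose image is not contained in a line. For a closed point $p\in\mathbb P^1$, let $|p|$ be the size of its residue field $\kappa(p)$. Put
$$\sigma_p=(1-|p|^{-1})^{\rho}(1+\rho|p|^{-1}+|p|^{-2}),\qquad \tau(X)=(1-q^{-1})^{-\rho}\prod_p\sigma_p .$$
Then $q^2\tau(X)$ is Peyre's Tamagawa number.

**Theorem A.** There is an absolute constant $q_0$ with the following property. Let $q\ge q_0$ be odd, and let $X$ be a smooth cubic surface whose 27 lines are defined over $\mathbb F_q$. The number of points of $X(\mathbb F_q(t))$ of height $q^n$ outside the lines is
$$\frac{\tau(X)}{120}\,q^{n+2}n^6+O_q(q^nn^5).$$

This follows from an estimate for each class.

**Theorem B.** Under the same hypotheses, there is an absolute $\delta>0$ such that every nonzero nef class satisfies
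$$\#M_\beta(\mathbb F_q)=q^{|\beta|+2}\bigl(\tau(X)+O_q(q^{-\delta\ell(\beta)})\bigr).$$

The central result is equidistribution with a positive level of distribution. In it, if $X$ has degree at least 6, then $\ell$ is the minimum over the toric boundary divisors.

**Theorem C.** For each $\varepsilon>0$ there are $\delta,d_0,q_1>0$ with the following property. Let $q\ge q_1$ be odd and let $X$ be split of degree at least 3. Suppose $d=|\beta|\ge d_0$ and $\ell(\beta)\ge\varepsilon d$. For every effective divisor $D\subset\mathbb P^1$ of degree at most $\delta d$ and every $j\in X(\mathcal O_D)$,
$$\#\{f\in M_\beta(\mathbb F_q):f|_D=j\}=\frac{\tau(X)\,q^{d+2}}{\#X(\mathcal O_D)}\bigl(1+O(q^{-\delta d})\bigr).$$

**Previous results.**

- Toric surfaces were treated by Bourqui [Bo], and split quintic surfaces by Bernert–Faisant–Glas [BFG].
- In degree 4, Das–Lehmann–Tanimoto–Tosteson [DLTT] proved an asymptotic formula for classes in an $\varepsilon$-shrunken nef cone, when $q^\varepsilon$ is large. Extensions appear in [FH, Ta1].
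- For cubic surfaces, the best upper bound I know is Glas's $O(q^{(1+\varepsilon)n})$, valid when $q^\varepsilon$ is large [Gl]. Tanimoto [Ta2] extends it to nonconstant surfaces. Lower bounds of the expected order are announced in [DLTT, §1.1].

To my knowledge, neither the asymptotic formula nor an upper bound of the expected order was known for any smooth cubic surface. We do not compute $q_0$, and we do not treat nonsplit surfaces.

**Method.** The sieves in [Ba, DLTT] take place in families of linear spaces. We sieve in a singular space of quasi-maps. Sections 3–5 control its singularities. Section 6 shows, by a Lefschetz theorem and an explicit contraction, that evaluation on $D$ is acyclic in a linear range. Section 7 applies Banerjee's resolution, and Section 8 treats the boundary of the nef cone.

The local models are in the spirit of Grinberg–Kazhdan and Drinfeld [Dr]. The contraction follows an idea of Gaitsgory [Ga]. The use of Katz's Betti number bound is due to Sawin–Shusterman (appendix to [DLTT]).

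## 2. Notation

In §§2–6 we work over $\overline{\mathbb F}_q$ with $q$ odd, and $X$ has degree 3, 4 or 5. The letter $C$ denotes absolute constants. We write $d=|\beta|$. Statements involving $\varepsilon$ are asserted for $d$ large in terms of $\varepsilon$, and constants $\delta,\delta_i>0$ depend only on $\varepsilon$.

An effective class of degree 1 is a line. A nonzero nef class has degree at least 2, with equality only for a conic class. If $\lambda$ is effective, $E$ is a line and $F$ is a conic class, then $\lambda\cdot E\le|\lambda|$ and $\lambda\cdot F\le2|\lambda|$. Put $a(\beta)=\min_F\beta\cdot F$.

### The Cox cone

The Cox ring is generated by the sections $s_E$ defining the lines, with quadratic relations [BP, TVV]. Its spectrum $Y$ is a normal cone of dimension $\rho+2$, acted on by the Néron–Severi torus $\mathbb T$. The stable locus $Y^\circ$ is the universal torsor. It consists of the points at which no two disjoint lines both have vanishing coordinate.

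Call a possibly empty set $I$ of disjoint lines *admissible* if its contraction $X_I$ has degree at most 5. Put $\lambda_I=-K+\sum_{E\in I}E$, a nef class.

**Lemma 2.1.** Let $x$ be an arc in $Y$ centred at $p$, with $x(p)$ singular. Then $I=\{E:s_E(p)\ne0\}$ is admissible, and $\operatorname{ord}_ps_E\ge\lambda_I\cdot E$ for all $E$.

*Proof.* Inverting the coordinates of a set of disjoint lines gives a Laurent polynomial ring over the Cox ring of the contraction. This is smooth when the contraction has degree at least 6, since it is then toric.

Two meeting lines form a singular fibre of a conic bundle. The equations of the singular fibres are pairwise independent members of a pencil. So if $I$ contained two meeting lines, it would contain all but at most one singular fibre, and $x(p)$ would be smooth. Hence $I$ is admissible.

For $E\notin I$, the section $s_E$ is, up to units, a form of degree $\lambda_I\cdot E$ in the coordinates of the lines of $X_I$. These all vanish at $p$. ∎

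### Quasi-maps

Let $Z_\beta$ be the affine scheme of tuples $x=(s_E)$ of binary forms of degrees $\beta\cdot E$ that satisfy the equations of $Y$. Put $e=d+\rho+2$. Let $Z'=Z'_\beta$ be the open set where no $s_E$ is identically zero.

The tuples with generic value in $Y^\circ$ form the semistable locus for $-K$. The torus acts freely on it, with projective quotient $\mathcal Q$ (compare [CKM]). Such a tuple induces a morphism $f:\mathbb P^1\to X$, its *main component*. Near $p$ we have $x=(t-p)^{\lambda_p}\tilde f$, where $\tilde f$ lifts $f$ to $Y^\circ$ and $\lambda_p$ is a cocharacter of $\mathbb T$, that is, a curve class. Thus
$$\operatorname{ord}_ps_E=\lambda_p\cdot E+\operatorname{ord}_pf^*E,\qquad \beta=[f]+\sum_p\lambda_p .$$

A nonzero $\lambda_p$ is a *bubble*, and $\sum|\lambda_p|$ is the *bubble degree*. Each $\lambda_p$ is effective, since it is nonnegative on base point free classes. It is also nonnegative on every line that misses $f(p)$. A point of $\mathcal Q$ is determined by its main component and its bubbles.

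### Depth

Let $\mathbf Q$ be the constant $l$-adic sheaf. A complex has *depth* $\ge a$ if it lies in ${}^pD^{\ge a}$. We use these facts from [BBD, §4].

- **(D1)** A complex of depth $\ge a$ with support of dimension $\le s$ lies in $D^{\ge a-s}$.
- **(D2)** Depth is not lowered by $i^!$ for an immersion $i$, or by $R\varphi_!$ for an affine map $\varphi$. The functor $R\varphi_*$ lowers it by at most the largest fibre dimension. Smooth pullback adds the relative dimension, and depths add under external products.
- **(D3)** Restriction to the zero locus of one function lowers depth by at most one.

For an irreducible closed $S\subset W$, let $\operatorname{dp}(S,W)$ be the lowest degree in which $i_S^!\mathbf Q$ is nonzero at the generic point. Then $\mathbf Q_W$ has depth $\ge a$ exactly when $\operatorname{dp}(S,W)+\dim S\ge a$ for all $S$. For $B$ closed, $i_B^!\mathbf Q\in D^{\ge k}$ exactly when $\operatorname{dp}(S,W)\ge k$ for all $S\subset B$.

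## 3. Most rational curves are very free

Let $b(f)$ and $b_L(f)$ be the smallest degrees of summands of $f^*T_X$ and $f^*T_X(-\log L)$, where $L$ is a line. Then $b\ge b_L$. Put $t_L(f)=\beta\cdot L-\#f^{-1}(L)$.

**Proposition 3.1.** Always $\dim M_\beta\le d+2$. If $\ell(\beta)\ge\varepsilon d$, then
$$\dim\{t_L\ge m\}\le d+2-m/4,\qquad \dim\{b\le\delta d\}\le d+2-\delta d .$$

Generic smoothness is unavailable, so we argue by degeneration. By blowing up general points, we may assume that $X$ is a cubic surface. The hypothesis then gives $a(\beta)\ge\varepsilon d$, which is all we use.

The loci in question are $\mathrm{PGL}_2$-invariant. At a cost of two dimensions we may therefore impose $f(\infty)=x_0$, where $x_0$ lies on no line. For the last two assertions we may also assume that $x_0$ lies on none of the finitely many conics tangent to a line.

Let $W$ be an irreducible family of such based maps, stable under rescaling $t$. Write $f$ for its generic member and $c=d-\dim W$. We must show
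$$c\ge0,\qquad t_L(f)\le4c,\qquad \max(b(f),c)>\delta d .$$

### Steps

Lifting $x_0$ to $Y^\circ$ embeds $W$ in $Z'$. By rescaling, its closure contains the tuple in which every $s_E$ is a multiple of $t^{\beta\cdot E}$.

Choose disjoint lines $E_1,E_2$ with $\beta\cdot E_i>0$. If $\beta\ne0$, we can even arrange $\beta\cdot E_i\ge d/3$. Indeed, the 27 conic classes sum to $-18K$, so one of them has $\beta\cdot F\ge2d/3$, and we take suitable components of two of its singular fibres.

The resultant of $s_{E_1}$ and $s_{E_2}$ cuts out a nonempty divisor in $\overline W$. Take the generic point of a component. Let $f'$ be its main component and $r\ge1$ its bubble degree. Let $n$ be the transcendence degree of the bubble positions over the field of $f'$. The family of $f'$ has
$$c'=c-(r-n-1).\tag{3.1}$$
Call $f\rightsquigarrow f'$ a *step* of degree $r$.

A bubble at a transcendental position is nef, so $n\le r/2$. Hence $c'\le c$, with equality in just two cases.

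- A *conic step* has one conic bubble, at a transcendental position.
- A *line step* has one line bubble, its *tooth*, at a point $p$. The tooth meets both $E_1$ and $E_2$. Call the step *transversal* if $f'$ meets the tooth transversally at $p$.

Every other step has $c-c'\ge r/4$. Continuing until $\beta=0$ proves $c\ge0$. It also shows that the other steps in any sequence have total degree at most $4c$.

**Lemma 3.2.** Every step satisfies
$$t_L(f)\le t_L(f')+r,\qquad b(f)\ge b(f')-r,\qquad b_L(f)\ge b_L(f')-3r.$$
Moreover:

1. A conic step has $t_L(f)\le t_L(f')$, $b(f)\ge b(f')$ and $b_L(f)\ge b_L(f')$.
2. A step with tooth $L$ has $b_L(f)\ge b_L(f')+1$ and $t_L(f)\le t_L(f')$. The last inequality is strict if the step is not transversal.
3. A step with tooth disjoint from $L$ has $t_L(f)\le t_L(f')$. If it is transversal, then $b_L(f)\ge b_L(f')$.
4. Every transversal line step has $b(f)\ge b(f')$.

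*Proof.* The claims about $t_L$ follow by counting distinct roots in
$$\lim s_L=s_L(f')\prod_p(t-p)^{\lambda_p\cdot L}.$$
In a conic step, the conic is general in its pencil or passes through $x_0$. It is therefore transversal to $L$, and the roots it absorbs are simple roots for $f$.

Now take a regular semistable model of the degeneration. A line bundle quotient of $f^*\mathcal V$ extends, after twisting by components of the special fibre, to a map to a line bundle that is nonzero on every component. Thus
$$\text{the smallest degree of }f^*\mathcal V\text{ is at least the sum of the smallest degrees on the components.}\tag{3.2}$$
The bundle $T_X(-K)\cong\Omega_X(-2K)$ is globally generated. Also $T_X(-\log L)=\pi^*T_{X_L}(-L)$, where $\pi$ contracts $L$. These facts give the general bounds. Both bundles are nef on a conic transversal to $L$, and $T_X(-\log L)|_L=\mathcal O(1)^2$. This proves (1) and (2).

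Finally, consider a transversal step with tooth $L'$, over a discrete valuation ring $R$. Near $p$, the section $s_{L'}$ is a unit and the composite to $X_{L'}$ is a morphism. Use the pullback of $T_{X_{L'}}$ near $p$ to extend $f^*\mathcal V$ to a bundle on $\mathbb P^1_R$. Here $\mathcal V$ is $T_X$, or $T_X(-\log L)$ with $L\cap L'=\varnothing$. The special fibre contains $f'^*\mathcal V$ with finite colength. Semicontinuity gives the remaining claims. ∎

### Tangencies

Put $F_L=-K-L$. While $\beta\cdot F_L>0$, choose $E_1,E_2$ in two singular fibres of $F_L$. The five lines meeting both are pairwise disjoint and include $L$. So conic and line steps do not decrease $t_L$.

At the end, the map covers the conic of class $F_L$ through $x_0$. It is then determined by the preimages of the two points where this conic meets $L$, so $t_L\le c$ at that stage. Lemma 3.2 now gives $t_L(f)\le4c$ for the original family.

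A *phase* is a sequence of steps using one fixed pair $E_1,E_2$. Call a step *regular* if it is a conic step or a transversal line step. Apply the bound just proved, at the end of a phase, to its five possible teeth. With Lemma 3.2 this gives:
$$\text{the irregular steps of a phase have total degree at most }Cc.\tag{3.3}$$

**Lemma 3.3.** For every $n\ge1$ we have $b_L(f)\ge-C\bigl(nc+(3/4)^nd\bigr)$.

*Proof.* Put $a=\beta\cdot F_L$. Choose $E_1,E_2$ in two singular fibres of $F_L$ with $\beta\cdot E_i\ge a/2$. Run a phase until one of these two numbers vanishes.

Each conic or line bubble $\lambda$ in the phase satisfies $\lambda\cdot E_i\le2\lambda\cdot F_L$. So $a$ falls to at most $3a/4+Cc$. By Lemma 3.2 and (3.3), $b_L$ rises by at most $Cc$. Repeat this $n$ times.

It remains to see that $b_L\ge-Ca$ always holds. Let $\varphi:X\to\mathbb P^1$ be given by $F_L$. The map $T_X(-\log L)\to\varphi^*T_{\mathbb P^1}$ is surjective outside a finite scheme of bounded length, lying in fibres that miss $x_0$. After pullback, its image has degree between $2a-Ca$ and $2a$, and its source has degree $a$. ∎

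### End of the proof

Fix $\eta$ small compared with $\varepsilon$. Suppose $b(f),c\le\delta d$, with $\delta$ small compared with $\eta$. Choose $E_i$ with $\beta\cdot E_i\ge d/3$, and run a phase until its total degree first reaches $a(\beta)/4$. Every map $g$ in the phase satisfies
$$b(g)\le\eta d,\qquad b_L(g)\ge-\eta d\ \text{ for all }L,\qquad a([g])\ge\varepsilon d/3 .\tag{3.4}$$

We claim that every conic step $g_0\rightsquigarrow g$ strictly lowers $b$. Suppose not, and let $F$ be the class of the conic. Equality in (3.2) forces the minimal quotient of $g^*T_X$ to agree, at the attaching point, with the normal direction of the conic. The minimal quotient is unique, because $b(g)<|[g]|/2$. The attaching point is transcendental. So this quotient is the image of the differential of the conic bundle $F$.

Let $n_i$ be the length of the preimage under $g$ of the node of the $i$th singular fibre. Then
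$$b(g)=2F\cdot[g]-\sum_{i=1}^5n_i .$$
If $L$ lies in the $i$th singular fibre, the corresponding quotient of $g^*T_X(-\log L)$ has degree
$$2F\cdot[g]-L\cdot[g]-\sum_{j\ne i}n_j .$$
The sum over the ten such lines is $8b(g)-F\cdot[g]$. This contradicts (3.4) and proves the claim.

By (3.3) and (3.4), the phase has $O(\eta d)$ conic steps. By Lemma 3.2(2), it has $O(\eta d)$ steps with each tooth. Its total degree is therefore $O(\eta d)$, a contradiction. This proves Proposition 3.1. ∎

Counting bubble positions as in (3.1) gives the following.

**Corollary 3.4.** The points of $Z'$ of bubble degree at least $m$ form a set of dimension at most $e-m/2$. Suppose $\ell(\beta)\ge\varepsilon d$. There is $\delta_0$ such that, for every sufficiently small $\gamma$, there is a $\mathbb T$-stable open set $Z^g\subset Z'$ with $\dim(Z'\smallsetminus Z^g)\le e-\gamma d/4$ on which
$$\sum|\lambda_p|\le\gamma d,\qquad t_L(f)\le\gamma d\ \text{ for all }L,\qquad b(f)\ge\delta_0d .$$

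## 4. Local structure

### Local models

Fix a blow-down $X\to\mathbb P^2$ with exceptional lines $E_i$, and write $s_i=s_{E_i}$. Choose linear coordinates $y_0,y_1,y_2$ with $y_0$ a monomial in the $s_E$. Every other line has an equation
$$P_E(y)=s_E\prod_is_i^{E\cdot E_i},$$
with exponents 0 or 1. Thus $Z'$ is the scheme of tuples of forms $(y,(s_i))$, with all $s_i$ and $P_E(y)$ nonzero, that satisfy these divisibilities.

Fix $z\in Z'$, with main component $f$. Fix a finite set $\Sigma\subset\mathbb P^1$ containing every $p$ with $z(p)\in\operatorname{Sing}Y$, and integers $n_p\ge1$ for $p\in\Sigma$. Put $m_p=\sum_E\operatorname{ord}_ps_E$.

On an étale neighbourhood $U$ of $z$, factor each $s_E$ as its monic Weierstrass polynomial $s_E^p$ at $p$ times a unit. Put
$$h_p=(t-p)^{n_p}\Bigl(\prod_Es_E^p\Bigr)^2.$$
There is a unique $\mathbb T$-valued function near $p$ whose action normalises $s_i$ to $s_i^p$ and $y_0$ to $y_0^p$. Let $\xi_1,\xi_2$ be the normalised $y_1,y_2$ modulo $h_p$.

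Let $\mathcal L_p$ be the scheme of all tuples $((s_E^p),\xi_1,\xi_2)$ for which $s_E^p\prod_i(s_i^p)^{E\cdot E_i}$ divides $P_E(y_0^p,\xi_1,\xi_2)$. We have a map $U\to\prod_\Sigma\mathcal L_p$, and the image of $z$ is the *base point*. The *bubble locus* of $\mathcal L_p$ is the closed set where the polynomials of two disjoint lines share a root.

**Lemma 4.1.**

(a) There is a vector bundle $\mathcal E$ on $\mathbb P^1$ such that $U$ is étale locally cut out by $h^1(\mathcal E)$ equations in $\prod\mathcal L_p\times\mathbb A^{h^0(\mathcal E)}$. Moreover $\chi(\mathcal E)=e-\sum e_p$, where $e_p$ depends only on $n_p$ and the orders at $p$.

(b) If $\Sigma$ contains all bubbles and $b(f)\ge\sum(n_p+3m_p)$, then $H^1(\mathcal E)=0$. So $U\to\prod\mathcal L_p$ is smooth at $z$.

(c) Every pointed $\mathcal L_p$ arises from a quasi-map with no bubble outside $p$ and with $b(f)$ arbitrarily large.

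*Proof.* Consider a small extension of Artin rings, with a lift of the local data given. Near $p$, a lift is obtained by choosing the normalising units and representatives of $\xi_1,\xi_2$ arbitrarily; the divisibilities are automatic. These lifts form a torsor under the lattice spanned by the Euler fields of $\mathbb T$ and by $h_p\partial_{y_1},h_p\partial_{y_2}$. Away from $\Sigma$, lifts form a torsor under $z^*T_Y$.

These lattices define $\mathcal E$. The relative tangent space is $H^0(\mathcal E)$, and $H^1(\mathcal E)$ is an obstruction space. The determinant of $T_Y$ on the smooth locus is trivial with weight $-K$. This proves (a).

In (b), the Euler fields span $\mathcal O^\rho\subset\mathcal E$. A vector field on $X$ differentiates $y_i/y_0$ to a function with at most a double pole along $y_0=0$. So $\mathcal E/\mathcal O^\rho$ contains $f^*T_X(-\sum(n_p+3m_p)p)$.

For (c), take $s_i=(t-p)^{\operatorname{ord}_ps_i}$, and take $y$ general of large degree with the prescribed residue modulo $h_p$. Then $f^*T_X$ has bounded colength in $f^*T_{\mathbb P^2}$, whose summands have large degree. ∎

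We now fix $\gamma$ small compared with $\delta_0$. On $Z^g$ we have $\sum_\Sigma m_p\le C(\gamma d+\#\Sigma)$. Hence (b) applies there whenever $\Sigma$ contains the bubbles and $\sum n_p\le3\gamma d$.

Let $\nu_p$ be the order at $p$ of the pullback of the Jacobian ideal of $Y$. Lemma 2.1 and the effective Nullstellensatz [Ko] give
$$\nu_p\le C\sum_{I\text{ admissible}}\ \min_{E\notin I}\operatorname{ord}_ps_E .\tag{4.1}$$
Choosing lines $E$ that miss $f(p)$ shows that $\nu_p\le C|\lambda_p|$.

**Lemma 4.2.** Near $z$, the scheme $Z'$ is cut out in a smooth variety with expected dimension at least $e-\sum\nu_p$. In particular $\mathbf Q$ has at least this depth there.

*Proof.* Let $\mathcal T^i=\mathcal Ext^i(Lz^*\mathbb L_Y,\mathcal O)$, with the twist given by $\beta$. The tangent space is $H^0(\mathcal T^0)$. There is an obstruction space of dimension at most $h^1(\mathcal T^0)+\operatorname{length}\mathcal T^1$ [Il, III.2].

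The sheaf $\mathcal T^1$ embeds in the torsion of the cokernel of the Jacobian matrix. This torsion has length $\sum\nu_p$.

The generator of $\det T_{Y^\circ}$ extends, by normality, to a polyvector of the ambient affine space along $Y$. Its pullback is a nonzero map $\mathcal O(d)\to\det\mathcal T^0$. Hence $\chi(\mathcal T^0)\ge e$. ∎

By Lemma 4.1(b,c), the sheaf $\mathbf Q$ has depth $\ge e_p-\nu_p$ on a neighbourhood of the base point of $\mathcal L_p$. It has depth $\ge e_p$ on the bubble-free part of that neighbourhood.

### The local models have one branch

We use [BLRT, Theorem 1.5], which extends Testa's theorem [Te] to positive characteristic. Let $S$ be a del Pezzo surface of degree at least 2 in odd characteristic, other than one specific surface of degree 2 in characteristic 3. Let $P$ be nef of degree at least 3, and not a multiple of a rational curve class of degree 2. Then $M_P$ is irreducible, and its general member is free and birational onto its image.

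It follows that, for every nonzero nef $P$ on $X$:
$$\text{the curves of class }P\text{ through a general point form an irreducible, generically free family.}\tag{4.2}$$
This is clear for multiples of a conic. Otherwise blow up the general point, with exceptional curve $E$. The resulting surface is not the exceptional one. If $|P|\ge4$, apply the theorem to the primitive nef class $P-E$. If $|P|=3$, the curves are lines in a plane, or singular plane sections of a cubic surface. The latter are parametrised by the smooth branch quartic of the blow-up.

**Proposition 4.3.** Near its base point, $\mathcal L_p$ is geometrically unibranch and its bubble locus is nowhere dense.

*Proof.* By Lemma 4.1, we may work at a point $z\in Z'/\mathbb T$ with one bubble $\lambda$, at $p$, and with $b(f)$ as large as we wish. By (3.2), Lemma 4.1(b) then applies at all nearby points. Products of unibranch germs are unibranch, so it suffices to treat $z$ itself.

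*Density.* Suppose the generic point $z_1$ of a component has a bubble. By Corollary 3.4 and Lemma 4.2, $z_1$ meets $\operatorname{Sing}Y$. Lemma 2.1 gives $z_1=(t-p_1)^{\lambda_I}z_2$. Since $p_1$ can be moved, it is transcendental over $z_2$. So the bubble at $p_1$ is exactly $\lambda_I$.

Apply Lemma 4.1(b,c) to this bubble. We obtain a component of a quasi-map space whose generic point is a free map with the single bubble $\lambda_I$, attached at a general point of $X$. Attaching a free curve of class $\lambda_I$ and smoothing gives a contradiction.

*Combs.* Let $\mathcal Z$ be the strict henselisation at $z$. Let $\mathcal G$ be the stack of stable maps to $\mathbb P^1\times X$ of class $(1,\beta)$ with $H^1(T_X)=0$ and main component in no line. It is smooth, and its nodes can be smoothed independently.

Recording the main component and the classes of the attached trees gives a morphism $\mathcal G\to\mathcal Q$, by Zariski's main theorem. So a point of $\mathcal G$ over $\mathcal Z$ determines a branch of $\mathcal Z$. Generisation does not change this branch.

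Let $\hat f$ be the generic deformation of $f$. Since $b(f)$ is large, the Weierstrass polynomials at $p$ of $f^*L$ and $f^*L'$ deform independently for any two distinct lines.

A *comb* is a point of $\mathcal G$ over $\mathcal Z$ with main component $\hat f$. Smoothing all nodes off the main component makes a comb *standard*. This means that each attached curve is either a line, called a tooth, or a general curve of nef class attached at an independent generic point.

The following replacements in a standard comb preserve the branch.

1. Replace two curves of nef classes $P_1,P_2$ by one of class $P_1+P_2$.
2. If $P\cdot L>0$, replace a curve of nef class $P$ and a tooth $L$ by a curve of class $P+L$.
3. Replace teeth $L\ne L'$ by a conic of class $L+L'$.

In each case, let the two attaching points collide, insert a contracted component, and smooth the nodes off the main component. In (2), use a free curve of class $P$ through the generic point of $L$. In (3), specialise $\hat f$ to pass through $L\cap L'$. The intermediate stable maps have $H^1(T_X)=0$. Indeed, $T_X|_L=\mathcal O(2)\oplus\mathcal O(-1)$, the nef curves are free, $L$ and $L'$ are transversal, and $b(f)$ is large.

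Call a standard comb *canonical* if it has at most one curve of nef class $P$, and its teeth are $a$ copies of one line $L$, with $P\cdot L=0$ if $a>0$. The class $\lambda=P+aL$ determines these data.

All canonical combs lie on one branch. To see this, note that the deformation of $f$, the attaching point, and the degree $a$ factor of the Weierstrass polynomial of $f^*L$ vary in a smooth germ. Over its generic point, the remaining choice is irreducible by (4.2).

*Induction.* We show by induction on $|\lambda|$ that every branch $V$ contains a canonical comb. The case $\lambda=0$ is clear.

If $\lambda\ne0$, the resultant of some two disjoint lines vanishes at $z$, and it cuts out a divisor in $V$. By the count in (3.1), the generic point of this divisor is a generic map $f_1$ with one conic or line bubble $\lambda_1$. This is a smooth point, by Lemmas 2.1 and 4.1(b).

The map $f_1$ specialises to $z/(t-p)^{\lambda_1}$. By induction it specialises to a canonical comb for that point. Carry the extra conic or line along. A conic remains attached at a generic point of the main component. A line becomes attached at a smooth point of the main component, of the nef curve, or of a tooth transversal to it.

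In each case we obtain a comb on $V$. Its standard form has teeth on at most two lines. Moves (1)–(3) make it canonical. ∎

## 5. Local cohomology grows with codimension

We do not know that $Z'$ is a local complete intersection. The following substitute holds at all its points.

**Proposition 5.1.** Every irreducible closed $S\subset Z'$ satisfies
$$\operatorname{dp}(S,Z')\ge\lfloor(e-\dim S)/C\rfloor .$$

*Proof.* We enlarge the class of spaces. Given integers $n_{Ej}\ge0$, not all zero for any fixed $j$, put
$$W=\Bigl\{(x,p_1,\dots,p_r)\in Z'_\beta\times(\mathbb P^1)^r:\ \prod_j(t-p_j)^{n_{Ej}}\text{ divides }s_E\text{ for all }E\Bigr\}.$$
Write $s_E'$ for the quotients and $n=\sum n_{Ej}$. We choose a large absolute constant $C_0$, and then a larger $C_1$. We prove by induction on $k$, for all such $W$, that
$$e-C_0n-\dim S\ge C_1k\quad\Longrightarrow\quad\operatorname{dp}(S,W)\ge k.\tag{5.1}$$
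The case $k=0$ is trivial. Assume (5.1) up to $k$, and let $S$ satisfy its hypothesis for $k+1$.

At the geometric generic point $w$ of $S$, consider the pairs $(p,I)$, with $I$ admissible, such that $(t-p)^{\lambda_I\cdot E}$ divides every $s_E'$. Dividing gives a point $w'$ of the corresponding space $W'$ for the class $\beta-\lambda_I$.

**Case 1: for some pair, $p$ is algebraic over the field of $w'$.**

Introduce a new marked point $u$. Impose the divisibility by $(t-u)^{\lambda_I}$ one equation at a time. This gives a chain of bounded length
$$W\times\mathbb P^1\supset W_1\supset\dots\supset W_m,$$
of spaces of the same type. The last is locally isomorphic to $W'\times\mathbb A^1$. All contain the closure $S_1$ of $(w,p)$, and $\dim S_1=\dim S$.

The map $W_1\to W$ chooses a root of a nonzero form, so it is finite and flat. The trace map on strict henselisations gives
$$\operatorname{dp}(S,W)\ge\operatorname{dp}(S_1,W_1).$$

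Let $S'\supsetneq S_1$ be irreducible in $W_i$, of dimension $\dim S_1+a$. Since the chain has bounded length, induction gives $\operatorname{dp}(S',W_i)\ge k+1-a$. So, near the generic point of $S_1$, the sheaf $\mathbf Q$ on $W_i\smallsetminus W_{i+1}$ has depth at least $\dim S_1+k+1$. By (D2), so does its extension by zero. Therefore
$$\operatorname{dp}(S_1,W_i)\ge\min\bigl(k+1,\operatorname{dp}(S_1,W_{i+1})\bigr).$$

Finally, $S_1$ is a divisor in $\overline{\{w'\}}\times\mathbb A^1$. Purity and induction give
$$\operatorname{dp}(S_1,W_m)=\operatorname{dp}(\overline{\{w'\}},W')+2\ge k+2 .$$

**Case 2: no pair has this property.**

Let $\Sigma$ be the set of points that $w$ maps to $\operatorname{Sing}Y$. No pair $(p,I)$ has $p$ marked. So, by (4.1), the marked points contribute at most $Cn$ to $\sum\nu_p$. Every unmarked $p\in\Sigma$ belongs to a pair by Lemma 2.1, and is transcendental over $w'$. There $\operatorname{ord}_ps_E=\lambda_I\cdot E$, so $\nu_p\le C$.

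Apply Lemma 4.1(a) at a general closed point of $S$. Let $B\subset\prod\mathcal L_p$ be the locus where at least $k+1$ of the unmarked factors have a bubble. Let $j$ be the inclusion of its complement.

By Proposition 4.3 and the Künneth formula, the fibre of $\mathbf Q\to Rj_*\mathbf Q$ lies in $D^{\ge k+1}$. By the remark after Lemma 4.2, $Rj_*\mathbf Q$ has depth at least $\sum e_p-C(n+k)$. By Lemma 4.1(a) and (D3), its pullback to $W$ has depth at least $e-C_0n-Ck$. Hence
$$\operatorname{dp}(S,W)\ge\min(k+1,\ e-C_0n-Ck-\dim S)=k+1 .\qquad∎$$

## 6. Evaluation is acyclic

Let $D\ne0$ be an effective divisor, and choose the coordinate so that $\infty\notin D$. Let $J$ be the smooth variety of maps $D\to Y^\circ$. Let $A_\beta\subset Z'_\beta$ be the open set with no bubble on $D$, and let $\operatorname{ev}:A_\beta\to J$ be restriction to $D$.

**Theorem 6.1.** If $\ell(\beta)\ge\varepsilon d$ and $\deg D\le\delta d$, the cone of $\mathbf Q_J\to R\operatorname{ev}_*\mathbf Q$ lies in $D^{\ge\delta d}$.

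Regard forms as polynomials in $t$. Then $A_{\beta+K}\subset A_\beta$ is the locus where all $s_E$ vanish at $\infty$.

### 6.1. A Lefschetz theorem

We first show that
$$R\operatorname{ev}_*\mathbf Q_{A_\beta}\longrightarrow R\operatorname{ev}_*\mathbf Q_{A_{\beta+K}}\quad\text{is an isomorphism in degrees}\le\delta d.\tag{6.1}$$

Put $m=\lfloor\eta d\rfloor$, where $\eta$ is small compared with $\gamma$, and assume $\deg D\le m$. Thus $\dim J\le Cm$. Let $N$ be $A_\beta\cap Z^g$ with the closure of the locus of bubble degree $\ge m$ removed. Put $N_0=N\cap A_{\beta+K}$.

By Corollary 3.4 and Proposition 5.1, we may replace $A_\beta,A_{\beta+K}$ by $N,N_0$ in degrees below $m/C$. By Lemma 4.2, the constant sheaves on $N$ and $N_0$ have depth $\ge e-Cm$.

Let $\mathbb P=\prod_E\mathbb P^{\beta\cdot E}$ parametrise the divisors of the $s_E$. Let $\Lambda\subset\mathbb P$ be the locus where they all contain $\infty$. Map $N$ to $\mathcal Q\times\mathbb P\times J$, and let $\mathcal K,\mathcal K_0$ be the derived direct images of $\mathbf Q_N,\mathbf Q_{N_0}$. We study the two maps
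$$\mathcal K\longrightarrow\mathcal K|_\Lambda\longrightarrow\mathcal K_0$$
after pushing forward to $J$.

**The first map.** Its fibre is a finite extension of nonnegative degree shifts of complexes $\mathcal K_I$. Here $I$ is a nonempty set of lines, and $\mathcal K_I$ is the extension by zero of $\mathcal K$ from the locus where none of the divisors indexed by $I$ contains $\infty$.

The fibres of $N\to\mathbb P^{\beta\cdot E}$ have dimension at most $e+m-\delta_1d$. Indeed, once the bubbles are fixed, $f^*E$ is fixed. Choose a subdivisor $D'\le f^*E$ of degree $\lceil\delta_1d\rceil\le b(f)$. Evaluation on $D'$ is smooth at $f$, so $f(D')\subset E$ imposes $\deg D'$ conditions.

To push $\mathcal K_I$ forward, first apply the proper map to $\prod_{E\in I}\mathbb P^{\beta\cdot E}\times J$. Then take compactly supported cohomology along an affine space. By (D2), the result has depth at least $\delta_1d-Cm$. By (D1), it lies in degrees at least $\delta_1d-Cm$.

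**The second map.** Let $\Delta$ be the direct image of its cone on $\mathcal Q\times J$.

For each line $E$, the sections of $-K+E$ define a morphism $\pi_E$ from $\mathcal Q$ to a projective space of tuples of forms of degree $d+\beta\cdot E$. The map $(\pi_E,\operatorname{ev})$ is quasi-finite on $N$. It determines $f$ and the positions of all bubbles other than multiples of $E$, and the remaining bubbles lie in $f^{-1}(E)$. The same two-stage pushforward therefore shows:
$$\Delta\text{ and all }R\pi_{E*}\Delta\text{ have depth at least }e-Cm.\tag{6.2}$$

*The good locus.* We claim that $\Delta$ lies in degrees $\ge m/C$ on $(Z^g/\mathbb T)\times J$. By Proposition 5.1, it suffices to show that the direct image of $\mathbf Q_{A_\beta}$ commutes there with restriction to $\Lambda$.

Apply Lemma 4.1(b). Take $\Sigma$ to consist of the bubbles, the support of $D$, and $\infty$, with $n_p=\max(1,\operatorname{mult}_pD)$. Act on $J$ by the normalising units. This gives a smooth map
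$$U\times J\longrightarrow\mathcal L_\infty\times\Bigl(\prod_{p\ne\infty}\mathcal L_p\times J\Bigr).$$
The locus $\Lambda$ is pulled back from the first factor. The condition $j\in\mathbb T\cdot x|_D$, which describes $A_\beta$, is pulled back from the second. Smooth base change and the Künneth formula prove the claim.

*Small sets.* Call a subset of $\mathcal Q$ *small* if its dimension is at most $d-\delta_2d$, where $\delta_2$ is independent of $\eta$. By (6.2) and (D1), the cohomology of $\Delta$ with supports over a small closed set lies in degrees at least $\delta_2d-Cm$. The set $(Z'\smallsetminus Z^g)/\mathbb T$ is small.

*Maps into lines.* Let $S_E\subset\mathcal Q$ be the locus where $f$ maps into $E$. It need not be small, but $\pi_E$ contracts it. It is the full preimage of the set of tuples whose main component is the constant map to the contracted point of $X_E$.

That point lies on no line of $X_E$, so each bubble pushes forward to a nef class. Its degree on $X_E$ is thus zero or at least 2. Consequently
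$$\dim\pi_E(S_E)\le(d+\beta\cdot E)/2\le d-\ell(\beta).$$
By (6.2), the cohomology of $\Delta$ with supports over $S_E$, pushed forward to $J$, lies in degrees at least $\varepsilon d-Cm$.

*Intersections.* On $S_E\cap S_{E'}$ the map $f$ is constant. If $f$ is constant, every bubble of degree 1 is a line through its value.

If at most two lines pass through this value, choose a conic class $F$ orthogonal to them. Since $F\cdot\beta\ge2\ell(\beta)$, the bubbles of degree $\ge2$ have total degree at least $\ell(\beta)$. There are then at most $d-\ell(\beta)/2$ bubbles, so this locus is small.

It remains to consider an Eckardt point $o=E\cap E'\cap E''$. Let $S_o$ be the locus where $f$ is constant at $o$. We show that $S_o\cap\overline{S_E\smallsetminus S_o}$ is small. On $S_E\smallsetminus S_o$ we have $f^*E'=f^*E''$. Comparing the orders of $s_{E'}$ and $s_{E''}$ gives
$$\sum_p\max\bigl(0,\lambda_p\cdot(E'-E'')\bigr)\le\beta\cdot E'.\tag{6.3}$$

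This condition is closed on $S_E$. To see this, write $E'-E''=H_1-H_2$, with $H_i$ base point free and orthogonal to $E$. A section of $H_i$ that is nonzero along $E$ pulls back to a form with divisor $\sum(\lambda_p\cdot H_i)p$. Then (6.3) is a lower bound on the degree of the greatest common divisor of two such forms.

On $S_o$, (6.3) allows at most $\beta\cdot E'/2$ bubbles of class $E''$. Intersect with $F=E+E'$, for which $F\cdot E''=2$. Again the bubbles of degree $\ge2$ have total degree at least $\ell(\beta)/2$. This proves smallness.

Thus, outside a small closed set, $\bigcup S_E$ is the disjoint union of the closed pieces $S_o$ and $S_E\smallsetminus\bigcup S_o$. The cohomology with supports in each piece is a direct summand of that for some $S_E$. So all of it lies in degrees at least a positive multiple of $d$. This proves (6.1).

### 6.2. The contraction

We show that, locally on $J$ and for large $n$, the inclusion $A_\beta\to A_{\beta-nK}$ is $\mathbb A^1$-homotopic over $J$ to a map that factors through $J$. Since (6.1) holds uniformly for the classes $\beta-nK$, this proves Theorem 6.1.

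Every finite subset of $X$ lies in an open set isomorphic to $\mathbb A^2$. To see this, choose general affine coordinates on $\mathbb P^2$. Choose a polynomial $\theta$ whose graph passes through the blown-up points $(u_i,\theta(u_i))$. The map
$$(u,v)\longmapsto\Bigl(u,\ \theta(u)+v\prod(u-u_i)\Bigr)$$
lifts to the required open embedding.

The preimage of this open set in $Y^\circ$ is a principal open set $Y_g\cong\mathbb A^2\times\mathbb G_m^\rho$. Let $\phi$ denote its coordinates. We work over the open set of $j\in J$ that factor through $Y_g$.

Choose polynomials $w(j)$, regular in $j$, with $w(j)\equiv\phi(j)\pmod D$. Arrange that the first two are monic of degrees $B$ and $B^2$, with $B$ very large. Put
$$x_s=\phi^{-1}\bigl((1-s)\phi(x)+s\,w(j)\bigr),\qquad j=x|_D .$$
This is a rational map to $Y$, regular on $D$ with value $j$. For $s\ne0$, its first two coordinates have poles of orders $B$ and $B^2$ at infinity. They therefore satisfy no equation of degree below $B$, so $x_s$ lies in no line. The same holds for $s=0$, since $x\in Z'$.

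Clear denominators with a polynomial $h(x,s)$ in $t$, regular in $(x,s)$ and invertible modulo $D$. Multiplying by its inverse modulo $D$, we may assume $h\equiv1\pmod D$. Since $Y$ is a cone, $h(x,s)x_s$ is a homotopy over $J$ inside some $A_{\beta-nK}$.

Linear interpolation of the scalar factor joins $h(x,0)x$ to $x$. It also joins $h(x,1)x_1$ to $h_1(j)x_1$, where $h_1(j)\equiv1\pmod D$ is a denominator for $x_1=\phi^{-1}(w(j))$. The last map depends only on $j$. ∎

## 7. Proof of Theorem C

If $X$ has degree at least 6, let the $s_E$ be the toric coordinates and take $Z^g=Z'$. Then $Z_\beta$ is a vector space, evaluation is linear and surjective, and $Z_\beta\smallsetminus Z'$ has codimension greater than $\ell(\beta)$. So Proposition 5.1 and Theorem 6.1 are immediate. We treat all degrees together.

We may assume $D\ne0$, since the case $D=0$ follows by summing over the values at one rational point. Lift $j$ to $\tilde j\in J(\mathbb F_q)$. Let $V\subset Z'$ be the locus $x|_D=\tilde j$. Let $V^\circ$ be the variety of bubble-free points of $Z_\beta$ with $x|_D=\tilde j$. Put $e'=e-\dim J$ and $R=\lfloor\delta_3d\rfloor$, with $\delta_3$ small. Assume $\dim J\le R/4$.

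### The resolution

Let $\omega=\mathbb D(\mathbf Q_{Z'})(-e)[-2e]$. It equals $\mathbf Q$ on the bubble-free part of $Z^g$. At the generic point of an irreducible $S$, it lies in degrees at most
$$2e-2\dim S-\operatorname{dp}(S,Z').\tag{7.1}$$

Let $V_r$ be the variety of pairs $(x,T)$, where $x\in V$ and $T$ is a set of $r$ distinct bubble positions of $x$. Apply Banerjee's resolution [Ba, Lemma 2.11] to the finite map $V_1\to V$. Its stalks are Koszul complexes, so it is exact for any finite map. Tensoring with $\omega$ gives a spectral sequence
$$E_1^{r,i}=H_c^i(V_r|_{Z^g},\omega\otimes\operatorname{sgn})\Longrightarrow H_c^{r+i}(V^\circ\cap Z^g,\mathbf Q).$$

We claim that
$$E_1^{r,i}=0\quad\text{for } r+i>2e-r.\tag{7.2}$$
By Proposition 4.3, local cohomology along the bubble locus of each $\mathcal L_p$ vanishes in degrees 0 and 1. By Lemma 4.1(b) and the Künneth formula, $\operatorname{dp}(S,Z^g)\ge2r$ whenever the generic point of $S$ has at least $r$ bubbles. In the toric case this holds because $S$ has codimension at least $r$. Now (7.1) gives (7.2).

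Consider total degrees at least $2e-R$. Only $r\le R$ occurs. By Proposition 5.1 and (7.1), we may replace $V_r|_{Z^g}$ by $V_r$ in these terms. In the Leray spectral sequence over the space of sets $T$, only fibre degrees at least $2e-4R$ occur.

The cohomology of the fibre over $T$ is dual to the cohomology of $Z'$ with supports in
$$\{x|_D=\tilde j,\quad x(p)\notin Y^\circ\text{ for all }p\in T\}.$$
Apply Theorem 6.1 to $D+T'$ for every $T'\subset T$, and use Mayer–Vietoris. In degrees at least $2e-4R$, the fibre has the cohomology of
$$\mathbf Q(-e')[-2e']\otimes\bigotimes_{p\in T}R\Gamma_{Y\smallsetminus Y^\circ}(Y,\mathbf Q)^\vee .\tag{7.3}$$
The comparison is induced by evaluation, so it respects Frobenius.

### Counting over large extensions

The cone $Y$ has the cohomology of a point, and $H^i(Y^\circ)$ has weights at least $i$. So (7.3) has weights at most $i+r$ in degree $i$. By Deligne's theorem, every term in the range considered has weights at most its total degree. The same holds for the abutment.

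In particular, weights greater than $2e-R$ do not occur in total degree $2e-R$. Their contribution to the abutment is therefore computed by the terms of larger total degree.

The factor of (7.3) at a closed point $p$ has trace $1-\sigma_p$. Apply the trace formula over $\mathbb F_{q'}$, where $q'=q^a$. With $\mu$ the Möbius function, we obtain
$$\#V^\circ(\mathbb F_{q'})=q'^{\,e'}\sum_{\substack{T\cap D=\varnothing\\ \deg T\le R}}\mu(T)\prod_{p\in T}(1-\sigma_p)+O(q'^{\,e-R/2}).$$
The error includes the points outside $Z^g$. It also includes the part of (7.3) in degrees below $2e-4R$, which contributes $O(q'^{\,r+(2e-4R+r)/2})$. Since $1-\sigma_p=O(|p|^{-2})$,
$$\#V^\circ(\mathbb F_{q'})=q'^{\,e'}\Bigl(\prod_{p\notin D}\sigma_p+O(q'^{\,-R/4})\Bigr).\tag{7.4}$$
The product is over closed points over $\mathbb F_{q'}$. So far, the implied constant may depend on everything except $a$.

### Uniformity

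By [Ka, Theorem 12], a subscheme of $\mathbb A^N$ defined by $r$ equations of degree at most $s$ has total compactly supported Betti number at most $3(s+2)^{N+r}$.

A tuple is bubble-free exactly when its anticanonical sections have no common zero. Following Sawin–Shusterman, express this by Bézout identities for $t_0^{2d-1}$ and $t_1^{2d-1}$. Adjoining their coefficients gives an affine-space bundle over $V^\circ$, defined by $O(d)$ equations of bounded degree in $O(d)$ variables. So $V^\circ$ has total Betti number at most $C^d$. The same argument and Proposition 3.1 give, for every nonzero nef class,
$$\#M_\beta(\mathbb F_q)\le C^dq^{d+2}.\tag{7.5}$$

Expand the product in (7.4) as $\sum c_i(a)q'^{\,-i}$. The coefficients are periodic in $a$, and $|c_i(a)|\le C^{i+\deg D}$.

If a finite sum $\sum n_\alpha\alpha^a$ is $O(x^a)$, then its terms with $|\alpha|>x$ cancel. Hence the Frobenius eigenvalues of absolute value greater than $q^{e'-R/4}$ contribute exactly the terms with $i<R/4$. Taking $a=1$, we find that (7.4) holds over $\mathbb F_q$ with implied constant $C^d$.

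Finally, sum over the lifts $\tilde j$ and divide by $\#\mathbb T(\mathbb F_q)$. Since
$$\#\mathbb T(\mathcal O_D)\cdot\#X(\mathcal O_D)=q^{\dim J}\prod_{p\in D}\sigma_p,$$
this gives Theorem C with relative error $O(C^dq^{-R/4})$. For large $q$, this is $O(q^{-\delta d})$. ∎

## 8. The whole nef cone

Let $X$ be a split cubic surface. We prove Theorem B. If $a(\beta)=0$, then $\ell(\beta)=0$ and (7.5) suffices. Classes of bounded degree are absorbed in the implied constant.

### Classes near a conic ray

Let $F$ be a conic class with $F\cdot\beta=a(\beta)=a\ge1$. Suppose $d\ge C_2a$, where $C_2$ is a large absolute constant. Contract five vertical lines to obtain $\mathbb P^1\times\mathbb P^1$, with $F$ as the first ruling.

A curve of class $\beta$ is a pair $(g,h)$ of maps to $\mathbb P^1$, of degrees $a$ and $a'=d/2+O(a)$, with prescribed multiplicities at five points. For fixed $g$, the conditions depend only on $h|_G$. Here $G$, of degree $5a$, is the pullback of the five singular values.

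Count pairs of forms of degree $n$, not necessarily coprime, that define an allowed map $G\to\mathbb P^1$. For $n\ge5a-1$, their number is a constant times $q^{2n}$. Remove common factors by Möbius inversion. The relevant series is
$$(1-u)(1-qu)\prod_{p\in G}(1-u^{\deg p})^{-1},$$
whose $n$th coefficient is $O(qC^{n+a})$. So the number of $h$ is $c\,q^{2a'}+O(C^dq^{10a+3})$, with $c$ independent of $a'$. Summing over $g$ gives
$$q^{-d-2}\#M_\beta(\mathbb F_q)=c'+O(q^{-d/2}),$$
where $c'$ is unchanged when multiples of $F$ are added to $\beta$.

Subtract multiples of $F$ until $C_2a\le d\le C_2a+2$. Since $\beta=(d/2)F+O(a)$, the class remains nef, and $\ell(\beta)$ and $a(\beta)$ are unchanged. We may therefore assume $a(\beta)\ge2\varepsilon_1d$ for an absolute $\varepsilon_1>0$.

### Contracting the lines of small degree

Let $\delta(\varepsilon)\le1/10$ be as in Theorem C, and define
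$$\varepsilon_{i+1}=\min\bigl(\varepsilon_i,\delta(\varepsilon_i/2)\bigr)/12 .$$
For some $i\le28$, no line has $\beta\cdot E\in[\varepsilon_{i+1}d,\varepsilon_id)$. Put $\delta=\delta(\varepsilon_i/2)$.

Let $E_1,\dots,E_s$ be the lines with $k_\nu=\beta\cdot E_\nu<\varepsilon_{i+1}d$. They are disjoint, because two meeting lines sum to a conic class. If $s=0$, Theorem C applies directly.

Otherwise, contract them to points $P_\nu\in X'$. The image $\beta'$ has degree $d'=d+\sum k_\nu$ and satisfies $\ell(\beta')\ge\varepsilon_id'/2$. Also $\sum k_\nu\le\delta d/2$. Möbius inversion gives
$$\#M_\beta(\mathbb F_q)=\sum_{\substack{D_\nu,T_\nu\\ \deg D_\nu=k_\nu}}\ \prod_\nu\mu(T_\nu)\cdot\#\{f\in M_{\beta'}(\mathbb F_q):f|_{D_\nu+T_\nu}=P_\nu\text{ for all }\nu\}.$$

Truncate the sum at $\sum\deg T_\nu\le\delta d/2$. This changes the weight of a map by at most $C^d$, and only if its strict transform has degree below $d-\delta d/2$. Such maps are bounded by (7.5), unless the strict transform lies in a line. In that case the image of the line in $X'$ is ample, so it has degree at least 3, and there are $O(q^{2d'/3+1})$ such maps.

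Apply Theorem C to each remaining term. The conditions are incompatible unless the divisors $D_\nu+T_\nu$ are disjoint. A point $p$ of multiplicity $n$ imposes a condition of density $|p|^{2-2n}/\#X'(\kappa(p))$. The terms with $\sum\deg T_\nu=r$ have total density at most $C^{d+r}q^{-\sum k_\nu-r}$. We may therefore sum the errors and remove the truncation from the main term.

For large $q$, the result is as follows. Up to $O(q^{d+2-\delta d/4})$, the count $\#M_\beta(\mathbb F_q)$ equals $\tau(X')q^{d+2}$ times the coefficient of $\prod w_\nu^{k_\nu}$ in
$$\prod_p\Biggl(1+\frac1{\#X'(\kappa(p))}\sum_\nu\frac{|p|\,w_\nu^{\deg p}-1}{1-w_\nu^{\deg p}/|p|}\Biggr)=\frac{G(w)}{\prod_\nu(1-w_\nu)(1-w_\nu/q)} .$$

For $|w_\nu|\le q^{1/4}$, the Euler factors of $G$ are $1+O(|p|^{-3/2})$. So $G$ is holomorphic and bounded there, and the coefficient is
$$(1-q^{-1})^{-s}G(1,\dots,1)+O(q^{-\min k_\nu/4}).$$
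Since $\#X(\kappa(p))=\#X'(\kappa(p))+s|p|$, we have
$$\tau(X')(1-q^{-1})^{-s}G(1,\dots,1)=\tau(X).$$
Finally, $\min k_\nu=\ell(\beta)$. Only finitely many absolute values of $\varepsilon$ were used, so one $q_0$ serves for all classes. This proves Theorem B. ∎

### Proof of Theorem A

The points of height $q^n$ outside the lines are the $\mathbb F_q$-points of the $M_\beta$ with $\beta$ nef and $|\beta|=n$.

The degree-one slice of the nef cone has normalised volume $1/120$ [De], and $-K$ is primitive. So there are $n^6/120+O(n^5)$ such classes. Each value of $\ell$ is taken by $O(n^5)$ of them, which gives $\sum_\beta q^{-\delta\ell(\beta)}=O(n^5)$. Summing Theorem B proves Theorem A. ∎
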